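# A least λ-term, and the incompleteness of Scott semantics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a closed λ-term $\mathbf U$ whose value lies below that of every closed term in every reflexive cpo. No algebraicity, effectivity or extensionality is assumed. Consequently all reflexive cpos satisfy an equation that is not provable by βη-conversion. This answers the problem of Honsell and Ronchi Della Rocca (TLCA Problem 22) in the negative. We also show that every nontrivial model in the continuous, stable, strongly stable or relational semantics has a $\Pi^0_2$-hard theory. This proves a conjecture of Berline, Manzonetto and Salibra, and shows that no such model has the least sensible theory $\mathcal H$. Finally, we show that no relational model is fully abstract for the resource λ-calculus.

## 1. Introduction

Breuvart [3] showed that the canonical relational model $\mathcal M_\infty$ is not fully abstract for the resource λ-calculus. Such a result leaves open whether the mismatch with syntax belongs to one model or to the whole semantics. For the pure λ-calculus, that question is one of the oldest in the subject. We settle it in the following four forms.

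A *reflexive cpo* is a directed-complete poset $D$ that has its Scott-continuous function space $[D\to D]$ as a retract. Its *theory* is the set of equations between closed λ-terms that it satisfies.

1. Is λβ or λβη the theory of a reflexive cpo? Are terms that are equal in *all* reflexive cpos at least convertible? Honsell raised the problem in 1983; see [13, 14] and [9].
2. Is $\mathcal H$, the theory generated by equating all unsolvable terms, the theory of a reflexive cpo [6, 7]?
3. Can a model in the continuous semantics, or in its stable or strongly stable refinement, have a recursively enumerable (r.e.) theory? Berline, Manzonetto and Salibra conjectured that it cannot [2, Conjecture 1].
4. Is *some* relational model fully abstract for the resource λ-calculus? Bucciarelli, Carraro, Ehrhard and Manzonetto asked this in response to Breuvart's counterexample [5, Question 9.1].

### Previous results

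Honsell and Ronchi Della Rocca [14] found a λ-theory that is not the theory of any reflexive cpo, and Salibra [18] found continuum many. For the first three questions, the best results I know are these.

- No graph model has theory λβ (Bucciarelli and Salibra [7]).
- No *effective* model has theory λβ or λβη, and no *effective* stable or strongly stable model has an r.e. theory (Berline, Manzonetto and Salibra [2]). Their conjecture was left open even for graph models.
- Extensional reflexive *Scott domains* satisfy equations outside λβη (Carraro and Salibra [8]).
- In an ordered model with theory λβ or λβη, the closed terms form an antichain (Selinger [19]).
- If continuity is weakened to $\omega_1$-continuity, there is a model with theory λβη (Di Gianantonio, Honsell and Plotkin [11]).

For the fourth question, the failure of full abstraction was known for $\mathcal M_\infty$, and more generally for models that are fully abstract for the calculus with tests [3, 4].

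### New results

We treat all reflexive cpos and all *finitely approximable* models. The second class, defined in §2, contains all stable, strongly stable and relational models.

Write $\underline n$ for the Church numeral of $n$, and put
$$h^{[n]}(d)=h\,\underline 0\,\bigl(h\,\underline 1\,(\cdots(h\,\underline{n-1}\;d)\cdots)\bigr),\qquad h^{[0]}(d)=d.$$

**Theorem A.** *There are closed λ-terms $\mathbf U$ and $\mathbf W$ such that the following hold in every reflexive cpo and every finitely approximable model.*

1. *$\mathbf U\le M$ for every closed λ-term $M$.*
2. *For every element $h\ge\mathbf U$, the sequence $h^{[n]}(\mathbf U)$ is increasing and has supremum $\mathbf Wh$.*

Let $\mathcal E$ be the set of closed equations that hold in all these models.

**Theorem B.**

1. *The equation $\mathbf{UK}=\mathbf{US}$ belongs to $\mathcal E$ but not to λβη.*
2. *Every consistent λ-theory containing $\mathcal E$ is $\Pi^0_2$-hard.*

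*In particular, the theory of a nontrivial reflexive cpo or finitely approximable model is not r.e., and is none of λβ, λβη, $\mathcal H$, $\mathcal H\eta$. The set of equations valid in all reflexive cpos is not r.e. either.*

The bound is optimal, because the theory $\mathcal H^*$ of Scott's $D_\infty$ is $\Pi^0_2$ [1, §16.2]. Theorem B also refutes the conjecture of [6] that $\mathcal H$ is the least sensible graph theory.

**Theorem C.** *No relational model is fully abstract for the resource λ-calculus, even equationally.*

As in [1, 2], completeness and continuity refer to directed sets. I make no claim about posets that only have suprema of ω-chains.

### The idea

The term $\mathbf U$ is a loop that runs through the numerals $y$ and tests whether $y=y$ at each step. At a limit point of the numerals, the result of this test lies below both truth values. We arrange that the loop body then returns a special kind of lower bound of all closed terms, which we call a *Park element*.

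If there is a greatest Park element, the loop body is a supremum of variants that stop after finitely many steps. Continuity of the fixed-point combinator then gives Theorem A. We never assume that this combinator computes least fixed points. The main work, in §4, is to prove that a greatest Park element exists in an arbitrary reflexive cpo.

## 2. Models and terms

### Order

A *dcpo* is a poset in which every (nonempty) directed set has a supremum. A map is *continuous* if it is monotone and preserves these suprema. A subset is *closed* if it is a lower set closed under directed suprema, and *open* if its complement is closed. Preimages of closed sets under continuous maps are closed.

We repeatedly use the following observation.

**Gluing.** *A monotone map between dcpos is continuous if its restrictions to a closed set $C$ and to the complement of $C$ are continuous.*

Indeed, a directed set with supremum in $C$ lies in $C$. A directed set with supremum outside $C$ has a cofinal part outside $C$.

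### Models

By a *model* we mean a λ-algebra [1, §5.2] whose carrier $D$ is a dcpo and whose application is continuous. Thus closed λ-terms with parameters from $D$ have values in $D$, and β-convertible terms have the same value. We identify terms with their values. Since $M(d)=(\lambda x.M(x))\,d$, values depend continuously on parameters. The phrase "closed term", used alone, means a term without parameters.

A reflexive cpo comes with continuous maps
$$\mathrm{app}:D\to[D\to D],\qquad \mathrm{lam}:[D\to D]\to D,\qquad \mathrm{app}\circ\mathrm{lam}=\mathrm{id}.$$
It is a model, with $ab=\mathrm{app}(a)(b)$ and $\lambda x.M(x)=\mathrm{lam}(d\mapsto M(d))$ [1, §5.4].

A model is *finitely approximable* if $\mathbf I=\lambda x.x$ is the supremum of a directed set of elements $p$ for which $\{pd:d\in D\}$ is finite. This class includes the following models.

* **Stable and strongly stable models.** These are the reflexive objects among dI-domains and among dI-domains with coherence. For a finite set $A$ of primes, downward closed among the primes, put $\pi_A(x)=\bigvee\{a\in A:a\le x\}$. The primes below $\pi_A(x)$ are exactly the members of $A$ below $x$. So $\pi_A$ is continuous and preserves nonempty meets, and the $\pi_A$ are directed in the stable order with supremum the identity. Also $\pi_A$ preserves coherence, since $\pi_A(X)$ is below $X$ in the Egli–Milner preorder. Take $p=\mathrm{lam}(\pi_A)$.
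* **Relational models.** These are reflexive objects $X$ of the category MRel, in which a morphism $X\to Y$ is a relation between finite multisets over $X$ and elements of $Y$. The carrier is the powerset of $X$. For finite $A\subseteq X$, let $p$ represent the morphism $\{([\alpha],\alpha):\alpha\in A\}$, so that $pd=d\cap A$.

### Terms

Let $\mathbf K=\mathbf T=\lambda xy.x$, $\mathbf F=\lambda xy.y$ and $\mathbf S=\lambda xyz.xz(yz)$. Let $\Theta$ be Turing's fixed-point combinator. Choose closed terms $\mathsf{Suc}$ and $\mathsf{Eq}$ such that $\mathsf{Suc}\,\underline n=_\beta\underline{n+1}$, and such that $\mathsf{Eq}\,\underline n\,\underline m$ converts to $\mathbf T$ if $n=m$ and to $\mathbf F$ otherwise. Define

$$
\begin{aligned}
\mathbf R&=\lambda zu.\;\Theta\bigl(\lambda v.\;z\,u\,(z\,\mathbf K\,(z\,\mathbf S\,(v\,v)))\bigr),\\
\Phi_h&=\lambda gy.\;\mathbf R\,(\mathsf{Eq}\,y\,y)\,\bigl(h\,y\,(g\,(\mathsf{Suc}\,y))\bigr),\\
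\mathbf W&=\lambda h.\;\Theta\,\Phi_h\,\underline 0,\\
\mathbf U&=\mathbf W\,\mathbf F .
\end{aligned}
$$

Since $\mathbf R\,\mathbf T\,u=_\beta u$, we have for all $n$
$$\Phi_h\,g\,\underline n=_\beta h\,\underline n\,(g\,\underline{n+1}),\qquad \mathbf Wh=_\beta h^{[n]}(\Theta\,\Phi_h\,\underline n).\tag{1}$$

## 3. Park elements

In this section $D$ is any model. Call $a\in D$ a *Park element* if
$$a\le\mathbf K,\qquad a\le\mathbf S,\qquad a\le aa .$$
The name refers to Park's variant of $D_\infty$ [17], which has such an element other than $\bot$; see also [14]. A least element is Park, and so is a directed supremum of Park elements.

**Lemma 1.** *Let $a$ be a Park element.*

1. *If all parameters of a term $M$ are $\ge a$, then $a\le M$. In particular, $a$ is below every closed term.*
2. *For every $y\in D$, the element $ay$ is the greatest Park element below both $a$ and $y$.*

*Proof.* (1) The set ${\uparrow}a$ contains $\mathbf K$ and $\mathbf S$ and is closed under application. The term $M$ is β-convertible to an applicative combination of $\mathbf K$, $\mathbf S$ and its parameters [1, §8.1].

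(2) By (1), $a$ is below each of
$$\lambda x.\mathbf K,\qquad\lambda x.\mathbf S,\qquad\lambda x.(ax)(ax),\qquad\lambda x.a,\qquad\lambda x.x .$$
Applying these inequalities to $y$ shows that $ay$ is Park, that $ay\le a$, and that $ay\le y$. If $b$ is Park and $b\le a,y$, then $b\le bb\le ay$. ∎

In particular, if $a$ and $b$ are Park and $b\le a$, then $ab=ba=b$.

**Lemma 2.** *If $z\le\mathbf T$ and $z\le\mathbf F$, then $\mathbf R\,z\,u$ is Park for every $u$.*

*Proof.* The hypothesis gives $zxy\le x$ and $zxy\le y$ for all $x,y$. The element $v=\mathbf Rzu$ satisfies $v=z\,u\,(z\,\mathbf K\,(z\,\mathbf S\,(vv)))$. Hence $v$ is below $\mathbf K$, $\mathbf S$ and $vv$. ∎

## 4. A reflexive cpo has a greatest Park element

In a complete lattice, the supremum of all Park elements is Park. In a general dcpo, even binary joins need not exist. We obtain the joins we need from a diagonal argument.

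**Lemma 3.** *Let $Y$ be a nonempty dcpo with a continuous binary operation. Suppose every continuous map $Y\to Y$ has the form $y\mapsto ry$ for some $r\in Y$. Then $Y$ has a least element.*

*Proof.* Every continuous $\varphi:Y\to Y$ has a fixed point: if $r$ represents $y\mapsto\varphi(yy)$, then $rr=\varphi(rr)$.

*Step 1: every element lies above a minimal element.* This step adapts the argument for Davis's converse to Tarski's theorem [10]. By Zorn's lemma, it suffices to show that every nonempty chain has a lower bound.

Suppose some chain has none. Choose a strictly decreasing transfinite sequence $(y_\alpha)$ coinitial in it. For $y\in Y$, let $\alpha(y)$ be the least $\alpha$ with $y\not\le y_\alpha$, and put $\varphi(y)=y_{\alpha(y)}$.

If $y\le y'$ then $\alpha(y')\le\alpha(y)$, so $\varphi$ is monotone. If $y$ is the supremum of a directed set, some member $s$ of that set satisfies $s\not\le y_{\alpha(y)}$, and then $\alpha(s)=\alpha(y)$. So $\varphi$ is continuous. But $y\not\le\varphi(y)$ for every $y$, so $\varphi$ has no fixed point, a contradiction.

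*Step 2: if $m$ is minimal and $m,u\le w$, then $m\le u$.* Define
$$
\varphi(y)=\begin{cases}
w&\text{if $y$ is not minimal},\\
u&\text{if $y$ is minimal and $yy=m$},\\
m&\text{if $y$ is minimal and $yy\ne m$}.
\end{cases}
$$
This map is monotone. The minimal elements form a closed set whose directed subsets are singletons, so $\varphi$ is continuous by gluing.

Let $r$ represent $\varphi$, and choose a minimal $s\le r$. Then $ss\le rs=\varphi(s)$. If $ss\ne m$, this says $ss<m$, which is impossible. So $ss=m$, and the inequality says $m\le u$.

*Step 3.* Fix a minimal element $m$. By Step 2, the upper set ${\uparrow}m$ is also a lower set. Suppose $u\notin{\uparrow}m$. The map with value $u$ on ${\uparrow}m$ and value $m$ elsewhere is continuous and has no fixed point. Hence ${\uparrow}m=Y$. ∎

For the rest of this section, $D$ is a reflexive cpo. It has a least element, by Lemma 3 if this is not already assumed. For a Park element $a$, let $P(a)$ be the set of Park elements below $a$.

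**Lemma 4.** *Let $b$ be Park and let $f:D\to D$ be continuous. Then $b\le\mathrm{lam}(f)$ if and only if $y\le f(y)$ for all $y\in P(b)$.*

*Proof.* If $b\le\mathrm{lam}(f)$ and $y\in P(b)$, then $y=by\le f(y)$.

Conversely, assume the condition. For any $y\in D$ we have $by\in P(b)$ and $by\le y$, so $by\le f(by)\le f(y)$. Thus $\lambda y.by\le\mathrm{lam}(f)$. By Lemma 1(1), $b\le\lambda y.by$. ∎

For a Park element $a$ and a closed set $C$, define
$$
L(a,C)=\mathrm{lam}\left(y\mapsto\begin{cases}ay&\text{if }y\in C\\ y&\text{if }y\notin C\end{cases}\right).
$$
The displayed map is monotone because $ay\le y$, and it is continuous by gluing. Lemmas 1 and 4 give, for every Park element $b$,
$$b\le L(a,C)\iff\text{every }y\in P(b)\cap C\text{ satisfies }y\le a.\tag{2}$$

Computing suprema pointwise and using continuity of lam gives two more facts.

- $L(a,C)$ is monotone in $a$ and preserves directed suprema in $a$.
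- If a nonempty family $\mathcal C$ of closed sets is closed under binary intersections, then the elements $L(a,C)$, for $C\in\mathcal C$, are directed with supremum $L(a,\bigcap\mathcal C)$.

Call a Park element $a$ *small* if $P(a)$ is finite.

**Lemma 5.** *Any two small Park elements $a,b$ have a least upper bound in $D$, and it is a small Park element.*

*Proof.* We use induction on $|P(a)|+|P(b)|$. Put $Y={\uparrow}a\cap{\uparrow}b$. This is a dcpo that contains $\mathbf K$ and $\mathbf S$ and is closed under application. We shall apply Lemma 3 to it.

The continuous map $y\mapsto(ay,by)$ takes values in the finite set $P(a)\times P(b)$. Hence its value at the supremum of a directed set is attained at a member of that set. Since $y\in Y$ exactly when $(ay,by)=(a,b)$, the set $Y$ is open.

For $y\notin Y$, at least one of the inclusions $P(ay)\subseteq P(a)$ and $P(by)\subseteq P(b)$ is strict. By induction, the join
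$$\psi(y)=ay\vee by$$
exists. The map $\psi$ is monotone on $D\setminus Y$, and is continuous there by the preceding paragraph. All its values lie below every element of $Y$.

Let $\varphi:Y\to Y$ be continuous. By gluing, the map $f$ equal to $\varphi$ on $Y$ and to $\psi$ elsewhere is continuous on $D$. It satisfies $f(y)\ge ay$ and $f(y)\ge by$ for all $y$. By Lemma 4, $\mathrm{lam}(f)\in Y$, and this element represents $\varphi$ on $Y$.

Lemma 3 now gives a least element $j$ of $Y$. It is the join of $a$ and $b$. It is Park because $\mathbf K$, $\mathbf S$ and $jj$ belong to $Y$.

It remains to show that $j$ is small. We claim that each $c\in P(j)$ is the least upper bound of $ac$ and $bc$. It is certainly an upper bound. Let $d$ be another one. If $y\in P(a)$ and $y\le c$, then $y\le ac\le d$ and $y\le j$, so $y\le jd$. By (2), $a\le L(jd,{\downarrow}c)$. The same holds for $b$, and therefore for $j$. Applying (2) to $j$ gives $c\le jd\le d$, which proves the claim.

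Thus $c\mapsto(ac,bc)$ is an injection of $P(j)$ into $P(a)\times P(b)$. ∎

The least element of $D$ is a small Park element. By Lemma 5 the small Park elements form a directed set. Its supremum, which we call $e$, is Park.

**Proposition 6.** *The element $e$ is the greatest Park element.*

*Proof.* Suppose that $b$ is Park and $b\not\le e$. Put
$$Q=\{y\in P(b):y\not\le e\}.$$
We first find a minimal element of $Q$, and then show that it is small.

Call a closed set $C$ *dense* if every $q\in Q$ lies above an element of $Q\cap C$. The set $D$ is dense. The intersection of two dense closed sets is dense, because closed sets are lower sets. Let $C_\infty$ be the intersection of all dense closed sets.

*Step 1: $C_\infty$ meets $Q$.* For a dense closed set $C$, consider the application $q=b\cdot L(e,C)$. By Lemma 1, $q\in P(b)$ and $q\le L(e,C)$. By (2), no element of $Q\cap C$ lies below $q$. Density gives $q\notin Q$, that is, $q\le e$.

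Taking the directed supremum over all dense closed $C$ gives $b\cdot L(e,C_\infty)\le e$. Hence $b\not\le L(e,C_\infty)$, since otherwise this application would equal $b$. By (2), there is an element $m\in Q\cap C_\infty$.

*Step 2: $m$ is minimal in $Q$.* Let $y\in Q$ with $y\le m$. The set
$$C={\downarrow}y\;\cup\;\{d\in D:yd\le e\}$$
is closed. It is also dense. Indeed, for $q\in Q$, either $yq\le e$, in which case $q\in C$, or $yq$ is an element of $Q\cap{\downarrow}y$ below $q$. Therefore $m\in C$. Since $ym=y\not\le e$, we must have $m\le y$.

*Step 3: $m$ is small.* By Step 2, every element of $P(m)\setminus\{m\}$ is below $e$. Consequently ${\uparrow}m=\{d:md\not\le e\}$, which is an open set. Let $C$ be its complement. By (2),
$$m\le L(e,C)=\bigvee\{L(a,C):a\text{ a small Park element}\}.$$
This supremum is directed and ${\uparrow}m$ is open, so $m\le L(a,C)$ for some small $a$. By (2) again, $P(m)\setminus\{m\}\subseteq P(a)$.

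Thus $m$ is small, so $m\le e$. This contradicts $m\in Q$. ∎

## 5. Proof of Theorem A

Say that $f\in D$ *stops* if there is an $n$ such that $f\,g\,\underline n$ is Park for every $g\in D$.

**Lemma 7.** *Let $D$ be a reflexive cpo or a finitely approximable model. For every $h\in D$, the element $\Phi_h$ is a directed supremum of elements that stop.*

*Proof for reflexive cpos.* Let $C_k$ be the least closed set containing $\{\underline n:n\ge k\}$. Suppose $y\in\bigcap_kC_k$. We claim that
$$\mathsf{Eq}\,y\,y\le\mathbf T\qquad\text{and}\qquad\mathsf{Eq}\,y\,y\le\mathbf F.\tag{3}$$

The closed set $\{x:\mathsf{Eq}\,x\,x\le\mathbf T\}$ contains all numerals, hence contains $y$. This gives the first inequality.

For each $m$, the closed set $\{x:\mathsf{Eq}\,x\,\underline m\le\mathbf F\}$ contains $C_{m+1}$, hence contains $y$. Therefore the closed set $\{x:\mathsf{Eq}\,y\,x\le\mathbf F\}$ contains all numerals, hence contains $y$. This gives the second inequality.

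By (3) and Lemma 2, $\Phi_h\,g\,y$ is Park for every $g$. Proposition 6 then gives
$$e\,(\Phi_h\,g\,y)=\Phi_h\,g\,y\qquad\text{for all }g\in D\text{ and }y\in\textstyle\bigcap_kC_k.\tag{4}$$

Define maps $F_k:D\times D\to D$ by
$$
F_k(g,y)=\begin{cases}e\,(\Phi_h\,g\,y)&\text{if }y\in C_k,\\ \Phi_h\,g\,y&\text{if }y\notin C_k.\end{cases}
$$
Since $ed\le d$ for all $d$, each $F_k$ is monotone, and it is continuous by gluing along $D\times C_k$. The sets $C_k$ decrease, so the maps $F_k$ increase. By (4), their pointwise supremum is $(g,y)\mapsto\Phi_h\,g\,y$.

Put $f_k=\mathrm{lam}(g\mapsto\mathrm{lam}(y\mapsto F_k(g,y)))$. These elements increase, with supremum $\lambda gy.\Phi_h\,g\,y=_\beta\Phi_h$. Each $f_k$ stops, because $f_k\,g\,\underline k=e\,(\Phi_h\,g\,\underline k)$ is Park by Lemma 1(2).

*Proof for finitely approximable models.* Let $p$ range over a directed set as in the definition, and put $f_p=\lambda gy.\Phi_h\,g\,(py)$. These elements are directed, with supremum $\lambda gy.\Phi_h\,g\,(\mathbf Iy)=_\beta\Phi_h$.

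Fix $p$. There are $n\ne m$ with $p\,\underline n=p\,\underline m$; call this element $y$. Since $p\le\mathbf I$, we have $y\le\underline n$ and $y\le\underline m$. So (3) holds by monotonicity. By Lemma 2, $f_p\,g\,\underline n=\Phi_h\,g\,y$ is Park for every $g$. ∎

*Proof of Theorem A.* Fix $h\in D$. By continuity, $\mathbf Wh=\Theta\,\Phi_h\,\underline 0$ is the supremum of the elements $\Theta f\,\underline 0$, where $f$ ranges over the directed set of Lemma 7.

Fix such an $f$, stopping at $n$, and put $g=\Theta f$. Then $g=fg\le\Phi_h\,g$. By (1),
$$g\,\underline i\le h\,\underline i\,(g\,\underline{i+1})\qquad\text{for all }i.$$
Moreover $g\,\underline n=f\,g\,\underline n$ is Park, so it is below every closed term. Therefore
$$\Theta f\,\underline 0\le h^{[n]}(g\,\underline n)\le h^{[n]}(M)\qquad\text{for every closed term }M.\tag{5}$$

Take $h=\mathbf F$. Then $h^{[n]}(M)=M$, so taking the supremum over $f$ in (5) gives $\mathbf U\le M$. This proves part 1. In particular, $\mathbf U$ is Park.

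Now let $h\ge\mathbf U$. By Lemma 1(1), both $h\,\underline n\,\mathbf U$ and $\Theta\,\Phi_h\,\underline n$ are above $\mathbf U$. The first fact shows that $h^{[n]}(\mathbf U)$ increases with $n$. The second, together with (1), shows that $h^{[n]}(\mathbf U)\le\mathbf Wh$. Finally, (5) with $M=\mathbf U$ gives $\mathbf Wh\le\bigvee_nh^{[n]}(\mathbf U)$. This proves part 2. ∎

We record a consequence for use in §7. A related characterization of least fixed points, by dinaturality in categories of domains, is due to Simpson [20].

**Corollary 8.** *Let $D$ be a reflexive cpo or a finitely approximable model. If $D$ equates all closed unsolvable terms, their common value is the least element $\bot$. If $D$ equates all closed terms with the same Böhm tree, then $\Theta f=\bigvee_nf^n\bot$ for every $f\in D$.*

*Proof.* The term $\mathbf U$ is unsolvable, as the reduction displayed in §6 shows, and so is $\mathbf{KU}$. Under the first hypothesis, every $d$ satisfies
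$$\mathbf U=\mathbf{KU}d=\mathbf Ud\le\mathbf Id=d.$$

By (1), the terms $\lambda f.\mathbf W(\mathbf Kf)$ and $\Theta$ both have Böhm tree $\lambda f.f(f(\cdots))$. Under the second hypothesis, Theorem A(2) therefore gives $\Theta f=\mathbf W(\mathbf Kf)=\bigvee_nf^n\bot$. ∎

## 6. Proof of Theorem B

### The explicit equation

For closed $M$, Theorem A gives $\mathbf U\le\mathbf UM\le(\mathbf{KU})M=\mathbf U$. Thus
$$(\mathbf UM=\mathbf U)\in\mathcal E\qquad\text{for every closed }M.\tag{6}$$
In particular, $\mathbf{UK}=\mathbf{US}$ belongs to $\mathcal E$.

To see that it is not in λβη, write $\Phi=\Phi_{\mathbf F}$ and let $N$ be a closed term convertible to a numeral. For variables $x,x'$, the term $\mathsf{Eq}\,N\,N\,x\,x'$ head-reduces to $x$. No term in this reduction is an abstraction, so it is a weak head reduction and is preserved by substitution. We obtain a nonempty weak head reduction
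$$
\Theta\,\Phi\,N\;\twoheadrightarrow\;\mathsf{Eq}\,N\,N\,\bigl(\mathbf F\,N\,(\Theta\,\Phi\,(\mathsf{Suc}\,N))\bigr)\,(\cdots)\;\twoheadrightarrow\;\Theta\,\Phi\,(\mathsf{Suc}\,N).
$$

Hence $\mathbf U$ has an infinite weak head reduction. By standardization, it is unsolvable and does not β-reduce to an abstraction. By postponement of η, it does not βη-reduce to one either.

Every βη-reduct of $\mathbf{UK}$ therefore has the form $U'\mathbf K$, and every βη-reduct of $\mathbf{US}$ has the form $U''\mathbf S$. By the Church–Rosser theorem, the two terms are not βη-convertible.

### Hardness

The set of indices of Turing machines that halt on every input is $\Pi^0_2$-complete. We reduce it to any consistent λ-theory $\mathcal T\supseteq\mathcal E$.

Choose a closed term $\mathsf{Halt}$ such that $\mathsf{Halt}\,\underline k\,\underline i\,\underline t$ converts to $\mathbf T$ if machine $k$ halts on input $i$ within $t$ steps, and to $\mathbf F$ otherwise. Put
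$$N_k=\lambda x.\;\mathbf W\,(\lambda tv.\;\mathsf{Halt}\,\underline k\,x\,t\,\mathbf I\,v).$$
If machine $k$ halts on $i$, then $N_k\,\underline i=_\beta\mathbf I$ by (1). If it does not, the sequence in Theorem A(2) is constantly $\mathbf U$, so $(N_k\,\underline i=\mathbf U)\in\mathcal E$.

Write $\langle a,b\rangle=\lambda z.zab$. For closed $N$, define the stream
$$\mathrm{Str}(N)=\mathbf W\,(\lambda yv.\langle Ny,v\rangle).$$
By (1), applying $\mathrm{Str}(N)$ to $i$ copies of $\mathbf F$ and then to $\mathbf T$ gives a term β-convertible to $N\,\underline i$. We claim that
$$\text{machine $k$ halts on every input}\iff\bigl(\mathrm{Str}(N_k)=\mathrm{Str}(\mathbf{KI})\bigr)\in\mathcal T.$$

Suppose the machine always halts. Then Theorem A(2) expresses both streams as the supremum of the same sequence
$$\mathbf U,\quad\langle\mathbf I,\mathbf U\rangle,\quad\langle\mathbf I,\langle\mathbf I,\mathbf U\rangle\rangle,\quad\dots$$
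So the equation is in $\mathcal E$.

Conversely, suppose the equation is in $\mathcal T$ and the machine diverges on $i$. Extracting the $i$-th entries shows that $\mathcal T$ proves $\mathbf U=N_k\,\underline i=\mathbf I$. By (6), it then proves $M=\mathbf IM=\mathbf UM=\mathbf U$ for every closed $M$. This contradicts consistency, and proves part 2.

The final assertions of Theorem B follow because a $\Pi^0_2$-hard set is not $\Sigma^0_2$. The theories λβ and λβη are r.e. The theories $\mathcal H$ and $\mathcal H\eta$ are $\Sigma^0_2$, since derivations are finite and unsolvability is $\Pi^0_1$. ∎

## 7. Proof of Theorem C

We use the resource λ-calculus of [3, 5]. Here $MN$ denotes application to a reusable argument, and $M[N]$ denotes application to a single linear argument. Let $\sqsubseteq$ be the observational preorder of [3, Definition 1], and let $\approx$ be the associated equivalence.

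A relational model of this calculus is a *linear* reflexive object of MRel [16]. This is a nonempty set $X$ with relations $\mathrm{abs}$ from $\mathcal M_f(X)\times X$ to $X$, and $\mathrm{app}$ in the other direction, such that $\mathrm{app}\circ\mathrm{abs}=\mathrm{id}$. Here $\mathcal M_f(X)$ is the set of finite multisets over $X$. Sums are interpreted as unions. The model is *equationally fully abstract* if closed terms have equal values exactly when they are related by $\approx$.

Put
$$B_n=\lambda v\,u_1\ldots u_n\,w.\;w[v\,u_1\cdots u_n],\qquad A=\Theta\bigl(\lambda f.\;B_0+\lambda vu.f(vu)\bigr).$$
Whenever $\Theta$ computes least fixed points, the value of $A$ is the union of the values of the $B_n$, $n\ge0$. We use two published facts.

* Inclusion of values in $\mathcal M_\infty$ implies $\sqsubseteq$ [5], and the theory of $\mathcal M_\infty$ on pure terms is $\mathcal H^*$ [15].
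* $\mathbf I\sqsubseteq A$ [3, Lemma 2; 4]. Breuvart writes his term slightly differently. It has the same value $\bigcup_nB_n$ in $\mathcal M_\infty$, so it is observationally equivalent to ours.

These facts give $A\sqsubseteq A+\mathbf I\sqsubseteq A+A\approx A$.

Suppose $X$ is equationally fully abstract. Then it satisfies $A+\mathbf I=A$ and all equations of $\mathcal H^*$. The theory $\mathcal H^*$ contains Böhm-tree equality and the equations
$$\mathbf I=\lambda xy.xy,\qquad\mathbf I=\mathbf J,\qquad\text{where }\mathbf J=\Theta(\lambda jxy.x(jy));$$
see [1, §16.2] and [12]. By Corollary 8, $\Theta$ computes least fixed points in $X$. Hence $\mathbf I\subseteq\bigcup_nB_n$.

The equation $\mathbf I=\lambda xy.xy$ gives $\mathrm{abs}\circ\mathrm{app}=\mathrm{id}$. Mutually inverse relations are bijections, so $\mathrm{abs}$ is a bijection. Write it as $(a,\alpha)\mapsto a::\alpha$, with $::$ associating to the right. The relational interpretation gives
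$$
\begin{aligned}
\mathbf I&=\{[\alpha]::\alpha\mid\alpha\in X\},\\
B_n&=\bigl\{[a_1::\cdots::a_n::\rho]::a_1::\cdots::a_n::[[\rho]::\tau]::\tau\;\bigm|\;a_i\in\mathcal M_f(X),\ \rho,\tau\in X\bigr\}.
\end{aligned}
$$

Since $X$ is nonempty, some $[\alpha]::\alpha$ belongs to some $B_n$. Injectivity of $::$ yields $\rho=[[\rho]::\tau]::\tau$. Thus there are $\rho,\sigma,\tau\in X$ with
$$\rho=[\sigma]::\tau,\qquad\sigma=[\rho]::\tau.\tag{7}$$

On the other hand, $\mathbf J=\bigcup_kJ_k$, where $J_0=\varnothing$ and
$$J_{k+1}=\bigl\{[[\beta_1,\dots,\beta_r]::\delta]::(a_1+\cdots+a_r)::\delta\;\bigm|\;r\ge0,\ \delta\in X,\ a_i::\beta_i\in J_k\bigr\}.$$

Call an element *bad* if it has the form $[\xi]::\xi'$ with $\xi,\xi'\in\{\rho,\sigma\}$. Suppose $J_{k+1}$ contains a bad element. By (7), in its description above we have $r=1$, $\beta_1\in\{\rho,\sigma\}$ and $a_1\in\{[\rho],[\sigma]\}$. So $a_1::\beta_1$ is a bad element of $J_k$.

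By induction, no $J_k$ contains a bad element. Hence $[\rho]::\rho$ belongs to $\mathbf I$ but not to $\mathbf J$. This contradicts $\mathbf I=\mathbf J$. ∎
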